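\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gga}{\gamma}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gL}{\Lambda}
\newcommand{\gs}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tf}{\textsc{f}}

\begin{document}
\title[Higher order critical point shift]{Higher order corrections to the critical point shift\\ of disordered pinning models}
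\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider pinning models with IID disorder of strength $\gb$ and return law $K(n)\sim c_Kn^{-1-\ga}$. For $\ga>1$ the difference between the quenched and annealed critical points is known to be asymptotic to an explicit multiple of $\gb^2$. We expand this difference further, for every $\ga\ge1$, assuming a polynomial rate in the asymptotics of $K(\cdot)$. The relative correction consists of terms of order $\gd$, $\gd^2\log(1/\gd)$, $\gd^2\log\log(1/\gd)$, $\gd^2$ and $\gb$, and we compute all five coefficients. Here $\gd$ is of order $\gb^{(\ga-1)/(\ga+1)}$ if $\ga>1$, and of order $|\log\gb|^{-1/4}$ if $\ga=1$. The remainder is $o(\gd^2)$ for $\ga<5$ and $o(\gb)$ for $\ga\ge5$. We obtain a similar expansion, as $\ga\nearrow1$, of the universal constant that governs the shift for $\ga\in(1/2,1)$.

The proof reduces the model to a dilute family of heavy-tailed rewards, to which we apply two renormalization schemes. One bounds the partition function from above and the other from below. Both follow a flow of Kosterlitz--Thouless type, and they agree also on the first correction to this flow.
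\end{abstract}
\maketitle

\section{Introduction}

In a pinning model a polymer collects a random reward each time it meets a defect line. Without interaction, the contacts form a renewal process whose inter-arrival law $K(n)$ decays like $n^{-1-\ga}$. The rewards are independent and identically distributed (IID), with mean $h$ and variance $\gb^2$. Wetting of a rough wall and DNA denaturation are the standard applications, see \cite{GB}.

The polymer is localized at the line when $h$ exceeds a critical value $h_c(\gb)$. Averaging the partition function gives the solvable annealed model, whose critical point satisfies $h_c^{ann}(\gb)\le h_c(\gb)$. The Harris criterion \cite{Harris} suggests that for small $\gb$ equality holds if $\ga<1/2$ and fails if $\ga>1/2$. Let us recall what is known about the {\sl shift} $h_c(\gb)-h_c^{ann}(\gb)$.

\begin{enumerate}
\item For $\ga<1/2$ it vanishes at small $\gb$ \cite{A,T}. In the {\sl marginal case} $\ga=1/2$ it is positive \cite{GLT}, and the asymptotics of its logarithm is given in \cite{BL}.
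\item In the {\sl relevant regime}, Derrida, Giacomin, Lacoin and Toninelli \cite{DGLT} used fractional moments to bound it below by a multiple of $\gb^2$ if $\ga>1$, and by $\gb^{2\ga/(2\ga-1)+o(1)}$ if $\ga\in(1/2,1)$. Alexander and Zygouras \cite{AZ} removed the $o(1)$ and treated $\ga=1$.
\item The {\sl leading term} is known to exist on both sides of $\ga=1$. For $\ga>1$, Berger, Caravenna, Poisat, Sun and Zygouras \cite{BCPSZ} proved that
\begin{equation}\label{eq:first}
h_c(\gb)-h_c^{ann}(\gb)\sim\frac{\ga\,\gb^2}{2(1+\ga)\mu},\qquad \mu:=\sum_n nK(n).
\end{equation}
For $\ga\in(1/2,1)$, Caravenna, Toninelli and Torri \cite{CTT} proved, under mild additional assumptions, that the rescaled shift converges to a universal constant. They did not determine its value.
\item At a {\sl heuristic level}, Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} argued that the transition is governed by a flow of Kosterlitz--Thouless type. For their toy model, Derrida and Retaux also computed perturbatively the first correction to the critical manifold. A continuous-time version of the toy model is solved in \cite{HMP}.
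\end{enumerate}

In this work we compute five further terms in \eqref{eq:first}. The same formula holds for $\ga=1$, and it yields an expansion of the constant of \cite{CTT} as $\ga\nearrow1$. The corrections decay slowly: for $\ga=1.15$, the value used for DNA denaturation, the small parameter is about $\gb^{0.07}$. The main step is to show that the flow of \cite{TC,DR}, with an explicit additional term, controls the original model.

Three questions are not settled here. We do not compute the constant of \cite{CTT} at a fixed $\ga<1$. For $\ga\ge5$ our remainder is smaller than the term of relative order $\gb$, but not than those of relative order $\gd^2$. Finally, we do not allow a non-trivial slowly varying factor in $K(\cdot)$.

\section{Model and main results}

Let $\tau$ be a recurrent renewal process started at $0$, with law $\bP$ and
\[
K(n):=\bP(\tau_1=n)>0,\qquad K(n)\sim c_Kn^{-1-\ga},\qquad \ga>1/2 .
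\]
Let $\{\go_n\}_{n\ge1}$ be IID with law $\bbP$, centered, of unit variance and with finite exponential moments. Set $\kappa_3:=\bbE[\go_1^3]$, $z_n:=e^{\gb\go_n+h}$ and
\[
Z_{n,\go}:=\bE\Big[\ind_{\{n\in\tau\}}\prod_{k\in\tau\cap[1,n]}z_k\Big],\qquad
\tf(\gb,h):=\lim_{n\to\infty}\frac1n\log Z_{n,\go}.
\]
The limit exists almost surely and in $L^1$. It is deterministic, non-negative and non-decreasing in $h$ \cite[Ch.~4]{GB}. The critical points are $h_c(\gb):=\sup\{h:\tf(\gb,h)=0\}$ and $h_c^{ann}(\gb):=-\log\bbE e^{\gb\go_1}$.

Write $\gs:=1+\ga$, $\vt:=1/\gs$ and $\mu(x):=\sum_{n\le x}nK(n)$. The length on which disorder is felt is
\[
N:=\min\{n\in\N:\ \gb^2n\ge2\mu(n)^2\}.
\]
With $\mu_\gb:=\mu(N)$, our small parameters are
\begin{equation}\label{eq:param}
\gep:=\frac{c_KN^{1-\ga}}{\mu_\gb},\qquad \gd:=\frac{\sqrt2\,\gep^{\vt/2}}{\Gamma(\vt)},\qquad\text{and we set}\quad \gL:=\log\frac1\gep .
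\end{equation}
Let $\psi:=\Gamma'/\Gamma$, $\Upsilon:=\psi(-\vt)-\psi(1)$ and
\begin{equation}\label{eq:dstar}
B_\ga:=\log\gs-1+2\vt\psi(\vt)+\tfrac23\vt\Upsilon,\qquad
d_*:=\gd-\frac{\gd^2}2\big(\vt\gL+\log\gL+B_\ga\big).
\end{equation}

Our first result concerns $\ga\ge1$.

\begin{theorem}\label{th:main}
Let $\ga\ge1$ and $K(n)=c_Kn^{-1-\ga}(1+O(n^{-a_0}))$ for some $a_0\in(0,1]$. For every $\kappa>0$, as $\gb\searrow0$,
\begin{multline}\label{eq:main}
h_c(\gb)-h_c^{ann}(\gb)=\frac{\gb^2}{2(1+\ga)\mu_\gb}\Big[\ga-\gd+\frac{\gd^2}2\big(\vt\gL+\log\gL+B_\ga\big)\\
+\ga\kappa_3\Big(1-\frac{2-\vt}{3\mu_\gb}\Big)\gb+o(\gd^2)+O(\gb\gd^{1/2-\kappa})\Big].
\end{multline}
\end{theorem}

For $\ga>1$ one may replace $\mu_\gb$ by $\mu$ and $N$ by $2\mu^2/\gb^2$, so that
\[
\gd=\frac{\sqrt2}{\Gamma(\frac1{1+\ga})}\Big(\frac{c_K}\mu\Big)^{\frac1{2(1+\ga)}}\Big(\frac{\gb}{\sqrt2\,\mu}\Big)^{\frac{\ga-1}{\ga+1}}.
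\]
If $\ga<5$ and $\kappa$ is small, the whole remainder in \eqref{eq:main} is $o(\gd^2)$. For $\ga=1$ one has $\gep\sim1/(2|\log\gb|)$, and the bracket equals $\Theta(\gep)+o(\sqrt\gep)$, where
\[
\Theta(\gep):=1-\sqrt{\frac2\pi}\,\gep^{1/4}+\frac{\sqrt\gep}\pi\Big(\frac12\log\frac1\gep+\log\log\frac1\gep+\psi(1)-\frac13-\frac53\log2\Big).
\]
The same function appears below $\ga=1$.

\begin{theorem}\label{th:below}
For $\ga\in(1/2,1)$, every limit point as $\gb\searrow0$ of
\[
\Big(\frac{c_K}{1-\ga}\Big)^{\frac1{2\ga-1}}\Big(\frac2{\gb^2}\Big)^{\frac\ga{2\ga-1}}\big(h_c(\gb)-h_c^{ann}(\gb)\big)
\]
equals $\frac12\Theta(1-\ga)+o(\sqrt{1-\ga})$ as $\ga\nearrow1$, uniformly in $K(\cdot)$.
\end{theorem}

Under the assumptions of \cite{CTT} the limit point is unique, and it is their constant in a different normalization.

\subsection{Conventions}
We prove both theorems at once, along a sequence of models. Either $K(\cdot)$ is fixed as in Theorem \ref{th:main} and $\gb\searrow0$, or $\ga\nearrow1$ and $\gb$ is as small as we need in terms of $K(\cdot)$. In the second situation $\gep\sim1-\ga$. In both, $\gep\asymp\gd^{2\gs}\to0$, $\gb^2N=2\mu_\gb^2(1+O(\gb^2))$ and, for some $c_0\in(0,1/4)$,
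\begin{equation}\label{eq:c0}
\gb\log N+\gep=O(\gd^{1+c_0}).
\end{equation}
Constants $c,C$ are uniform along the sequence. We write $O^*(x)$ for a quantity that is $O(x\gd^{-a})$ for every $a>0$. A quantity is {\sl negligible} if it is $O(\gd^a)$ for every $a$. We fix the scales
\[
w=b_0:=\gL^2,\qquad r:=\gL^3,\qquad \ell:=\gL^4,\qquad H:=\gL^{20},\qquad m:=e^H,
\]
and omit integer parts. A {\sl cell} is an interval $(iN,(i+1)N]$. A {\sl block} is made of $w$ cells, and a {\sl stretch} of $\ell$ cells. We use constantly that $x\mapsto x^\gga$ and $x\mapsto(1+x)^\gga-1$ are subadditive for $\gga\le1$, and that
\begin{equation}\label{eq:elem}
(1+x)^\gga-1\le x^{\gga'}\qquad(x\ge0,\ \gga\le\gga'\le1).
\end{equation}

A {\sl trajectory} is a set $A=\{a_1<\dots<a_p\}\subset\N$, with $p\ge1$. Its weight is $\pi(A):=\prod_i z_{a_i}\prod_{i<p}K(a_{i+1}-a_i)$. Let $W_n:=\sum_{A\subset[1,n]}\pi(A)$. Since $Z_{n,\go}\le W_n$ and $Z_{n+1,\go}\ge z_{n+1}W_n\min_{k\le n}K(k)^2$, the free energy is also the growth rate of $W_n$.

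\subsection{Sketch of the proof}
Put $h-h_c^{ann}(\gb)\approx(1-\theta)\gb^2/(2\mu_\gb)$ and measure lengths in cells. If the polymer avoids long excursions, its partition function is close to $\exp(\sqrt2B_t-\theta t)$, with $B$ a Brownian motion. The rare regions where this process climbs are called peaks. Peaks of weight larger than $x$ have frequency $x^{-\theta}/\Gamma(\theta)^2$, and a jump of length $g$ costs $\gep g^{-\gs}$. Jumping between high peaks is therefore profitable when $\theta<\vt$, which explains \eqref{eq:first}.

Nearby peaks can be joined into higher ones, and this lowers the tail exponent. Let $\vt+u(t)$ be the exponent once jumps of length up to $e^t$ are allowed. We will find a discrete version of
\begin{equation}\label{eq:ode}
u'=-y,\qquad y'=-\gs uy-2\Upsilon y^2 .
\end{equation}
Without its last term this is the flow of \cite{TC,DR}. The last term accounts for the option of visiting a low peak next to a high one. The flow starts at the length $g_0:=\gL/\vt$, below which it is cheaper to follow the line than to jump. There $y=\theta\gep^\theta g_0^{1-\gs\theta}/\Gamma(\theta)^2$. The separatrix of \eqref{eq:ode} is $y=\frac\gs2u^2(1+\frac23\Upsilon u+\dots)$, and the initial point lies on it when $\theta\approx\vt(1+d_*)$.

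Sections \ref{sec:walk} and \ref{sec:peaks} establish the initial condition, and Section \ref{sec:flow} analyzes the flow. Sections \ref{sec:deloc} and \ref{sec:loc} contain the two renormalization schemes. Their alternation of joining and erasing is borrowed from strong disorder renormalization, see \cite{IM}. The use of exponential laws comes from \cite{DR,HMP}.

\section{Reduction to a random walk}\label{sec:walk}

Given $\theta_*=\vt+O(\gd)$, we take
\begin{equation}\label{eq:h}
h=h_c^{ann}(\gb)+\frac{(1-\theta_*)\gb^2}{2\mu_\gb}\Big[1+\kappa_3\gb\Big(1-\frac{2-\theta_*}{3\mu_\gb}\Big)\Big].
\end{equation}
Let $\hat\bP$ be the law of the renewal whose gaps are conditioned to be at most $N$, and let $\hat\mu:=\hat\bE\tau_1$. Set
\[
\hat z_n:=\bP(\tau_1\le N)z_n,\qquad \Pi_{a,b}:=\prod_{n=a}^b\Big(1+\frac{\hat z_n-1}{\hat\mu}\Big),\qquad\varphi_0(u):=N\log\bbE\,\Pi_{1,1}^u .
\]
Note that $\bP(\tau_1>N)=O(\gep\mu_\gb/N)$. The first four moments of $\Pi_{1,1}-1$ are therefore
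\[
\frac{h-h_c^{ann}(\gb)}{\mu_\gb},\qquad\frac{\gb^2+\kappa_3\gb^3}{\mu_\gb^2},\qquad\frac{\kappa_3\gb^3}{\mu_\gb^3},\qquad0,
\]
up to $O((\gb^2+\gep)/N)$. Taylor's formula and \eqref{eq:h} give $\varphi_0(\theta_*)=O(\gb^2+\gep)$. They also give $\varphi_0(u)=u(u-\theta_*)+O(\gb+\gep)$, locally uniformly and together with two derivatives.

We treat in parallel {\sl case D} (delocalization, upper signs) and {\sl case L} (localization, lower signs). Fix $\kappa\in(0,1/4)$ and set
\[
\varsigma:=\gd^{-\kappa}\sqrt{\gd(\gb^2+\gep)},\qquad\eta:=\varsigma/\gd,\qquad\theta:=\theta_*\mp2\varsigma,\qquad S_n:=\log\Pi_{1,n}-\frac{n\varphi_0(\theta)}{N\theta}.
\]
Then $\varsigma=O(\gd^{1+c_0})$, and the drift added in $S$ is $\pm(2+o(1))\varsigma$ per cell. The function $\varphi(u):=\log\bbE e^{uS_N}$ satisfies
\begin{equation}\label{eq:phi}
\varphi(\theta)=0,\qquad\varphi(u)=u(u-\theta)+O(\gd^{1+c_0}),
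\end{equation}
again with two derivatives. Let $\tilde\bbP$ be the IID law under which each step of $S$ is tilted by $e^{\theta S_1}$. By Doob's inequality, the oscillation of $S$ in a cell has bounded exponential moments of all orders, under both $\bbP$ and $\tilde\bbP$.

Let $\hat Z_{a,b}$ be the weight of the trajectories from $a$ to $b$ whose gaps are at most $N$. For cells $i\le j$ define
\[
P_{ij}:=\frac{\mu_\gb}{N^2}\sum\hat Z_{a,b},\qquad V_{ij}:=\frac1{N^2}\sum e^{S_b-S_{a-1}},
\]
where the sums run over $a\le b$, with $a$ in cell $i$ and $b$ in cell $j$. The {\sl defect} is $\Delta_{ij}:=P_{ij}\ind\{P_{ij}>e^\eta V_{ij}\}$ in case D, and $\Delta_{ij}:=V_{ij}\ind\{P_{ij}<e^{-\eta}V_{ij}\}$ in case L.

\begin{lemma}\label{lem:defect}
The sum $\sum_{j\ge0}\bbE[\Delta_{0j}^{\theta-\gl}]e^{\vt\gl j/4}$ is negligible, uniformly in $\gl\in[\gd^2/\gL,1/\ell]$.
\end{lemma}

\begin{proof}
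Set $\chi_k:=\ind_{\{k-1\in\tau\}}-1/\hat\mu$, $\mathsf y_k:=(\hat z_k-1)/\Pi_{k,k}$ and
\[
\rho_n:=\hat\bE\prod_{k\le n}(1+\mathsf y_k\chi_k),\qquad\rho'_n:=\hat\bE\Big[\chi_n\prod_{k<n}(1+\mathsf y_k\chi_k)\Big].
\]
Then $\rho_n=\rho_{n-1}+\mathsf y_n\rho'_n$ and
\begin{equation}\label{eq:ratio}
\mu_\gb\hat Z_{1,n}/\Pi_{1,n}=\big(1+\mathsf y_n(1-1/\hat\mu)\big)\big(\rho_{n-1}+\hat\mu\rho'_n\big).
\end{equation}
Under $\tilde\bbP$ the $\mathsf y_k$ have mean $\mathsf a_1=O(\gb^2/\mu_\gb)$, variance asymptotic to $\gb^2$, and $L^p$ norms $O(\gb)$. We use hypercontractivity \cite[Sec.~3]{MOO}: for $p\ge2$, the $L^p$ norm of a multilinear polynomial in such variables is at most the $L^2$ norm obtained after multiplying each $\mathsf y_k-\mathsf a_1$ by a constant $C_p$. Write $\bbE'$ for the expectation after this change, and $\mathsf a_2:=\bbE'\mathsf y_1^2\asymp\gb^2$.

Let $\chi'$ be built from an independent copy of $\tau$. By $1+x\le e^x$ and by Jensen's inequality,
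\begin{align*}
\bbE'\rho_n^2&\le\hat\bE^{\otimes2}\exp\sum_{k\le n}\big(\mathsf a_1(\chi_k+\chi_k')+\mathsf a_2\chi_k\chi_k'\big),\\
\bbE'\rho_n&\ge\exp\Big(\mathsf a_1\hat\bE\sum_{k\le n}\chi_k-n\mathsf a_1^2\Big).
\end{align*}
Now $\chi_k\chi'_k=(\ind_{\{k-1\in\tau\cap\tau'\}}-\hat\mu^{-2})-(\chi_k+\chi'_k)/\hat\mu$. H\"older's inequality and Lemma \ref{lem:renewal} give, for $n\le(j+1)N$,
\[
\bbE'(\rho_n-1)^2\le\mathcal E_j:=\exp\big(O^*(\gb^2+\gep)(1+j)\big)-1 .
\]
Moreover
\[
\bbE'(\rho_n-1)^2-\bbE'(\rho_{n-1}-1)^2\ge\frac{\mathsf a_2}2\bbE'(\rho'_n)^2-\frac{2\mathsf a_1^2}{\mathsf a_2}\bbE'(\rho_{n-1}-1)^2,
\]
and $\mathsf a_1^2/\mathsf a_2=O(1/N)$. Summing over at most $N$ consecutive values of $n$ gives $N^{-1}\sum\hat\mu^2\bbE'(\rho_n')^2\le C\mathcal E_j$.

Define $P^0_{0j}$ like $P_{0j}$, with $\Pi_{a,b}$ in place of $\mu_\gb\hat Z_{a,b}$. Then $P_{0j}/P^0_{0j}$ is an average of ratios \eqref{eq:ratio}. The weights of this average are at most $N^{-2}$ times an exponential of the oscillations in cells $0$ and $j$. Hence, for every $p$,
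\begin{equation}\label{eq:Lp}
\|P_{0j}/P^0_{0j}-1\|_{L^p(\tilde\bbP)}\le C_p\sqrt{\mathcal E_j}.
\end{equation}
If $\Delta_{0j}>0$ then
\[
|\log(P_{0j}/P^0_{0j})|\ge\eta/2+\varsigma j\ge c\,\gd^{-\kappa}\sqrt{(\gb^2+\gep)(1+j)}.
\]
By \eqref{eq:c0} and \eqref{eq:Lp}, this event has negligible $\tilde\bbP$-probability for $j\le\gd^{-2}\gL^3$. By \eqref{eq:phi}, the $L^3(\tilde\bbP)$ norm of $e^{-\theta S_{(j+1)N}}V_{0j}^{\theta-\gl}$ is at most $Ce^{-\vt\gl j/2}$. Changing measure and using H\"older's inequality,
\[
\bbE\Delta_{0j}^{\theta-\gl}\le Ce^{-\vt\gl j/2}\big(1+\sqrt{\mathcal E_j}\big)\,\tilde\bbP(\Delta_{0j}>0)^{1/3}.
\]
Since $O^*(\gb^2+\gep)=o(\gl)$, the terms with $j>\gd^{-2}\gL^3$ are negligible as well.
\end{proof}

A {\sl path} is a sequence of segments $[a_1,b_1]<[a_2,b_2]<\dots$ such that the cells of $b_i$ and $a_{i+1}$ are at distance $g_i\ge1$. We call $g_i$ the length of the $i$-th {\sl jump}. The weight of a path is
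\[
\prod_iN^{-2}e^{S_{b_i}-S_{a_i-1}}\prod_iq(g_i),\qquad q(g):=\gep e^{\pm2\eta}g^{-\gs}\exp(\pm Cg^{-a_0}),
\]
with $q(1):=0$ in case L, and $a_0:=1$ in the setting of Theorem \ref{th:below}. Cut each trajectory at its gaps longer than $N$. This shows that, up to defects, the weights $e^{\mp\eta}\mu_\gb N^{-2}\pi(A)$ are dominated by those of paths in case D, and dominate them in case L. The comparison holds for each choice of the cells containing the ends of the segments.

From now on $\gep$ stands for $\gep e^{\pm2\eta}$, and $\gd,\gL,d_*$ are modified accordingly. This changes $d_*$ by $O(\gd\eta)=O(\varsigma)$. The rest of the paper proves the following statement.

\begin{proposition}\label{prop:main}
Fix $a_*>0$ and let $\theta=\vt(1+d_*\pm a_*\gd^2)$. Eventually along the sequence, $\tf(\gb,h)=0$ in case D and $\tf(\gb,h)>0$ in case L.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:below}]
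Since $a_*$ is arbitrary, $h_c(\gb)$ is given by \eqref{eq:h} with $\theta_*=\vt(1+d_*)+o(\gd^2)+O(\varsigma)$. As $\varsigma=o(\gd^2)+O(\gb\gd^{1/2-\kappa})$, this is \eqref{eq:main}. For fixed $\ga<1$ and $\gb\searrow0$, the parameter in \eqref{eq:param} satisfies $\gep\to1-\ga$, and
\[
\frac{\gb^2}{2\mu_\gb}\sim\Big(\frac{1-\ga}{c_K}\Big)^{\frac1{2\ga-1}}\Big(\frac{\gb^2}2\Big)^{\frac\ga{2\ga-1}}.
\]
Replacing $\ga$ by $1$ in the coefficients of \eqref{eq:main} costs $O(\gep)$. The sequence of laws $K(\cdot)$ with $\ga\nearrow1$ is arbitrary, so Theorem \ref{th:below} follows.
\end{proof}

\section{The distribution of peaks}\label{sec:peaks}

A jump is {\sl short} if its length is at most $r$. In this section all paths have only short jumps. We begin with a rough bound. Let $|\gga-\theta|\le2/\ell$, and let $\mathcal W$ be the weight of the paths that lie in $n$ given consecutive stretches and make at least $p$ jumps. Then
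\begin{equation}\label{eq:rough}
\bbE\,\mathcal W^\gga\le C^n\ell^2(\ell\gd)^{2p}.
\end{equation}
To see this, decompose according to the cells of the ends of the segments, and use $\bbE V_{ij}^\gga\le Ce^{(j-i)\varphi(\gga)}$ and $\sum_{g\le r}q(g)^\gga\le C\gd^2\log r$. The same bound holds when the first or last segment is cut at a prescribed cell boundary.

An interval {\sl rises} ($\uparrow$) if the increment of $S$ across it is positive. Otherwise it {\sl falls} ($\downarrow$). Since $\varphi(\theta/2)<-c$, an interval of $v$ cells satisfies
\begin{equation}\label{eq:rise}
\bbP(\uparrow)\le e^{-cv},\qquad\tilde\bbP(\downarrow)\le e^{-cv}.
\end{equation}
For a block both quantities are negligible. Let $A_n:=N^{-1}\sum_{k=1}^ne^{S_k}$, and let $t_v:=\bbE[A_{2vN}^\theta;\uparrow\downarrow]$, where the arrows refer to the two halves of $(0,2vN]$.

\begin{lemma}\label{lem:end}
For $1\le v\le w$,
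\[
\bbE A_{vN}^\theta=\frac{\theta v}{\Gamma(\theta)}+O(1),\qquad t_v=\frac{\theta v}{\Gamma(\theta)}+O(e^{-cv})+O^*(\gd^{1+c_0}).
\]
\end{lemma}

\begin{proof}
Since $\bbE e^{\theta S_1}=1$, we have $\bbE A_{n+1}^\theta=\bbE(A_n+1/N)^\theta$. For $n\ge N$ the negative moments of $A_n$ are bounded, so
\[
\bbE A_{n+1}^\theta-\bbE A_n^\theta=\tfrac\theta N\big(\bbE A_n^{\theta-1}+O(1/N)\big).
\]
A step of $S$ equals $\sqrt{2/N}\,\go_n-\theta/N$ plus a term of mean $O(\gd^{1+c_0}/N)$ and variance $O(\gb^2/N)$. By \cite{KMT}, the first $n$ partial sums of $\go$ can be coupled to a Brownian motion with a uniform error that is $O(\log n)$ in $L^2$. So $S_{\lceil tN\rceil}$ is within $O^*(\gd^{1+c_0})$ of $\sqrt2B_t-\theta t$ on $[0,2w]$, in the same sense.

By \cite{Duf}, the inverse of $\int_0^\infty e^{\sqrt2B_t-\theta t}\dd t$ is a Gamma variable of shape $\theta$. Its moment of order $1-\theta$ is $1/\Gamma(\theta)$. Therefore
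\[
\bbE A_n^{\theta-1}=1/\Gamma(\theta)+O(e^{-cn/N})+O^*(\gd^{1+c_0})\qquad(N\le n\le2wN).
\]
Summation gives the first claim. It also gives the second claim with $\bbE A_{2vN}^\theta-\bbE A_{vN}^\theta$ in place of $t_v$.

Write $A_{2vN}=A'+A''$, according to the two halves. If the first half falls, then by \eqref{eq:rise} the term $A''$ contributes $O(e^{-cv})$ to the moment, which leaves $\bbE[A_{vN}^\theta;\downarrow]$. On $\uparrow\uparrow$ the same is true of $A'$, which leaves $\bbE[A_{vN}^\theta;\uparrow]$. Hence $\bbE A_{2vN}^\theta=t_v+\bbE A_{vN}^\theta+O(e^{-cv})$.
\end{proof}

Let $\zeta_n$ be the weight of the portions of path that cross $n$ given consecutive stretches and jump over each of the $n-1$ inner boundaries. Here the first and last segments are cut at the outer boundaries, and there is one factor $N^{-2}$ per jump. Call a stretch {\sl good} if its first and last blocks rise and no $\gL+2$ consecutive blocks in it fall. Define a measure on $\mathbb R$ by
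\[
\mathsf m:=\sum_{n\ge1}\bbP(\log\zeta_n\in\cdot)\ \text{ in case D},\qquad\mathsf m:=\bbP(\log\zeta_1\in\cdot\,,\text{ good})\ \text{ in case L},
\]
and let $\Phi(\gga):=\int e^{\gga x}\mathsf m(\mathrm dx)$.

\begin{lemma}\label{lem:stretch}
One has $\Phi'=\vt\ell(1+O(\ell/H))$ on $[\theta-3/H,\theta]$, and $\Phi(\theta_1)=1$ for some
\begin{equation}\label{eq:theta1}
\theta_1=\theta-\tfrac12\vt\gd^2\big(\log(r/g_0)+o(1)\big).
\end{equation}
The function $\mathsf g(x):=e^{\theta_1x}\sum_{n\ge0}\mathsf m^{*n}(x,\infty)$ is bounded by $C$. It equals $(1+o(\gd))/(\theta^2\ell)$, uniformly in $x\ge\ell^3$.
\end{lemma}

\begin{proof}
{\sl The exponent.} By \eqref{eq:rough} and \eqref{eq:rise}, $\Phi(\gga)=e^{\ell\varphi(\gga)}+O^*(\gd^2)$ for $|\gga-\theta|\le2/\ell$. Convexity gives the estimate on $\Phi'$. For \eqref{eq:theta1} it then suffices to show that
\begin{equation}\label{eq:Phitheta}
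\Phi(\theta)-1=\tfrac12\ell\vt^2\gd^2\big(\log(r/g_0)+o(1)\big).
\end{equation}
Paths with two or more jumps contribute $O^*(\gd^4)$. A single jump over a given boundary, or meeting a given block, contributes $O(\gd^2r)=o(\ell\gd^2)$. For the other paths, the stretch fails to be good only if some block not met by the jump falls, and this is negligible by \eqref{eq:rise}. So in both cases we may replace $\Phi(\theta)$ by $\tilde\bbE(1+U)^\theta$, where $e^{S_{\ell N}}U$ is the part of $\zeta_1$ with exactly one jump.

Let $\iota:=\gL^{-1/4}$ and $\gga_\pm:=\theta(1\pm\iota/2)$. Split $U=U_1+U_2+U_3$, according to whether the jump is shorter than $(1-\iota)g_0$, intermediate, or longer than $(1+\iota)g_0$. The part of $U$ that comes from two given cells at distance $g$ has $\gga$-moment at most $Cq(g)^\gga e^{g\varphi(\theta-\gga)}$ under $\tilde\bbP$. Hence $\tilde\bbE U_1^{\gga_+}$ and $\tilde\bbE U_3^{\gga_-}$ are at most $C\ell^2\gep^\theta e^{-c\iota^2\gL}=o(\gd^2)$. Since
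\[
U_3^\theta-U_3^{\gga_-}\le(1+U)^\theta-1\le U_1^{\gga_+}+(U_2+U_3)^\theta,
\]
it remains to estimate two moments of order $\theta$.

Divide the stretch into intervals of $v:=\sqrt\gL$ cells. For the upper bound, group the jumps according to the intervals containing their ends. A group contributes at most $(\bbE A_{vN}^\theta)^2\max q^\theta$. For the lower bound, use the disjoint events on which these intervals follow a given pattern $\uparrow\cdots\uparrow\downarrow\cdots\downarrow\uparrow\cdots\uparrow$. On each, keep the jumps from the pair $\uparrow\downarrow$ to the pair $\downarrow\uparrow$. By \eqref{eq:rise} and time reversal, such an event contributes at least $(1-\ell e^{-cv})t_v^2\min q^\theta$. By Lemma \ref{lem:end}, both sums equal
\[
\ell\,\theta^2\Gamma(\theta)^{-2}\gep^\theta\big(\log(r/g_0)+o(1)\big),
\]
which is \eqref{eq:Phitheta}.

{\sl The renewal function.} Let $T_n$ be the random walk with step law $e^{\theta_1x}\mathsf m(\mathrm dx)$, so that $\mathsf g(x)=\sum_nE[e^{-\theta_1(T_n-x)};T_n>x]$. We have $Ee^{-T_1/\ell}\le1-c$ and $Ee^{T_1/\ell}\le C$. Thus $T$ spends a bounded mean time in any unit interval, and $\mathsf g\le C$.

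The law of $T_1$ is within $O^*(\gd^{1+c_0})$, in Kolmogorov distance, of the Gaussian law of mean $\theta\ell$ and variance $2\ell$. For $S_{\ell N}$ under $\tilde\bbP$ this follows from \eqref{eq:phi} and the Berry--Esseen theorem. Apart from a mass $O^*(\gd^{2-5\theta/4})=O(\gd^{5/4})$, the jumps displace this law by at most $\gd^{5/4}$.

Let $x\in[\ell^3,2\ell^3]$. The terms with $n>\ell^3$ are negligible, so we may replace $T$ by the Gaussian walk at a cost $O^*(\gd^{1+c_0})$. The Gaussian density $p_t$ of mean $\theta t$ and variance $2t$ satisfies
\[
\int_0^\infty e^{ist}p_t(x)\dd t=\frac{\exp\big(\frac x2(\theta-\sqrt{\theta^2-4is})\big)}{\sqrt{\theta^2-4is}}\qquad(x>0).
\]
By Poisson summation, $\sum_np_{n\ell}(x)-1/(\theta\ell)$ is negligible for $x\ge\ell^3$. This proves the claim on $[\ell^3,2\ell^3]$. For larger $x$, apply the Markov property when $T$ first exceeds $x-2\ell^3$. The overshoot exceeds $\ell^3$ with probability at most $C\sum_{k\ge0}P(T_1>\ell^3+k)$, which is negligible.
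\end{proof}

From now on lengths are measured in blocks. We set
\[
R_0:=\gL\mp3,\qquad k(g):=\gep(wg)^{-\gs}\exp(\pm Cg^{-a_0}),
\]
so that $k$ is decreasing on $[R_0,\infty)$. A {\sl family of peaks} is a countable collection of random weights $\xi_o\ge0$, covariant under shifts by one block. Each peak $o$ has a first block $s(o)$ and a last block $f(o)$, and $\xi_o$ depends only on the randomness in blocks $s(o),\dots,f(o)$. We write $l(o):=f(o)-s(o)$, and $\sum'$ for the sum over the peaks with a given first block. The {\sl gap} from $o$ to $o'$ is $s(o')-f(o)$.

\begin{proposition}\label{prop:initD}
In case D there is a family of peaks with the following properties. Up to a factor independent of $n$, $W_n$ is at most the sum of $\prod\xi_{o_i}\prod k(\mathrm{gap})$ over the sequences of peaks that meet $[1,n]$ and have gaps larger than $R_0$. With $\theta_0:=\theta_1-\gd^2/\gL$,
\begin{align}
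\sum\nolimits'\bbP(\xi_o>x)&\le(1+o(\gd))\,w\,\Gamma(\theta)^{-2}x^{-\theta_0}&&(\log x\ge H),\label{eq:tailD}\\
\sum\nolimits'\bbE\big[\xi_o^{\theta_1-\gl}\big]e^{\vt\gl l(o)/4}&=O^*(1/\gl)&&(\gd^2/\gL\le\gl\le2/H).\label{eq:momD}
\end{align}
\end{proposition}

\begin{proof}
Cut at the jumps that are not short, and ignore defects for the moment. Consider a path from block $I$ to block $J$. Set $s:=I$ if $I$ falls, and $s:=I-1$ otherwise. Set $f:=J$ if $J$ falls, and $f:=J+1$ otherwise. Lay out stretches starting from the right end of block $s+1$, and consider their boundaries up to the left end of block $f-1$. Such a boundary is a {\sl cut} if it lies inside a segment.

A peak collects the paths with given $s$, $f$ and set of cuts. We also record whether there is a jump before the first cut, and whether there is one after the last. If there is a cut, the weight is a product of independent factors: an initial factor, one variable $\zeta_n$ between each two successive cuts, and a final factor.

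There are $\ell/w$ final factors without a jump. In the notation of the proof of Lemma \ref{lem:end}, each has $\theta$-moment $\bbE(A'\ind_{\{f-1\,\uparrow\}}+A''\ind_{\{f\,\downarrow\}})^\theta$. By \eqref{eq:rise} this is $t_w$, up to a negligible error. There is one initial factor without a jump, and by time reversal it has the same moment. By \eqref{eq:rough}, the end factors with a jump have total $\theta$-moment $O^*(\gd^2)$. All end factors together have moments $O^*(1)$ of orders $\theta\pm1/\ell$, so passing from $\theta$ to $\theta_1$ costs $O^*(\gd^2)$.

Convolve $\sum_n\mathsf m^{*n}$ with the laws of the logarithms of the end factors. By Lemma \ref{lem:stretch}, for $\log x\ge H$ the resulting tail is
\begin{equation}\label{eq:conv}
(1+o(\gd))\,t_w\cdot\frac{\ell\,t_w}w\cdot\frac{x^{-\theta_1}}{\theta^2\ell}=(1+o(\gd))\frac{w\,x^{-\theta_1}}{\Gamma(\theta)^2}.
\end{equation}
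Peaks without a cut have total moment $O^*(1)$ of order $\theta+1/\ell$, so their tail is a negligible multiple of $x^{-\theta_1}$. The bound on $\Phi'$ and \eqref{eq:rough} give $\sum_n\bbE[\zeta_n^{\theta_1-\gl}]e^{\vt\gl n\ell/4}\le1-c\gl\ell$. Summing a geometric series gives \eqref{eq:momD}.

Finally, the terms containing at least one defect form additional peaks, one for each choice of first and last cell. Such a term alternates defects and paths. By Lemma \ref{lem:defect} and the bound just proved, these peaks give a negligible contribution to \eqref{eq:momD}. By Markov's inequality they do not affect \eqref{eq:tailD}.
\end{proof}

In case L, a {\sl cluster} is a maximal set of rising blocks in which successive elements are at distance at most $\gL+2$. Let $s$ be the block just before it and $f$ the block just after it. Its weight is the sum of $e^\eta\mu_\gb N^{-2}\pi(A)$ over the trajectories that start in block $s$ or $s+1$ and end in block $f-1$ or $f$. Apart from the first one, the clusters are IID. They are independent of the distances between them, which equal $\gL+2$ plus IID geometric variables.

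\begin{proposition}\label{prop:initL}
In case L, let $\theta_0:=\theta_1$ and $H\le\log x\le2\gd^{-7/4}$. The mean number per block of clusters with weight larger than $x$ and length at most $\gd^{-3}$ is at least $(1+o(\gd))\,w\,\Gamma(\theta)^{-2}x^{-\theta_0}$.
\end{proposition}

\begin{proof}
Consider the following configurations, read from left to right: $\gL+2$ falling blocks, the last of which is $s$; one rising block; $n\ge0$ good stretches; between $1$ and $\ell/w$ rising blocks; $\gL+2$ falling blocks, the first of which is $f$. For a given $s$ these events are disjoint, and each produces a cluster. Keep the paths for which all stretch boundaries are cuts and all jumps are inside the good stretches. Their weight factorizes, and by \eqref{eq:rise} the sum of its tails is again \eqref{eq:conv}.

We must subtract the weight of the paths with a defect. Take $\gga:=\theta-\gd^{7/4}$. Then $\sum_j\bbE V_{0j}^\gga\le C\gd^{-7/4}$ and $\sum_{g\le r}q(g)^\gga=O^*(\gd^2)$. By Lemma \ref{lem:defect}, the subtracted weight has negligible total $\gga$-moment. It therefore exceeds $\gd^2x$ with a frequency that is a negligible multiple of $x^{-\gga}$, and $x^{-\gga}\le Cx^{-\theta_1}$. Finally, by \eqref{eq:rise}, clusters longer than $\gd^{-3}$ have frequency at most $e^{-\gd^{-3}}$.
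\end{proof}

\section{The flow}\label{sec:flow}

This section contains the computations common to the two schemes. At stage $j$ the gaps up to $R_j$ have been dealt with, and weights larger than $x\ge x_j$ have frequency $\nu_j(x/x_j)^{-\theta_j}$. Here
\[
R_j:=m^jR_0,\qquad x_j:=e^{b_0}(wR_{j+1})^\gs/\gep .
\]
We set
\[
u_j:=\theta_j-\vt,\qquad Y_j:=u_j-u_{j+1},\qquad y_j:=\theta_j\nu_jR_{j+1}e^{b_0\theta_j},
\]
and also $\gga:=\vt+1/H$ and $\Xi:=\gs H+2b_0-2\Upsilon$. The initial values are the exponent $\theta_0$ of Section \ref{sec:peaks} and $\nu_0=(1+o(\gd))w\Gamma(\theta)^{-2}x_0^{-\theta_0}$. A step is performed only if
\begin{equation}\label{eq:range}
|u_j|\le u_0,\qquad\gd^4\le y_j\le\gd^2,
\end{equation}
and all error terms are uniform in $j$. Note that $\nu_jR_{j+1}$ is negligible, thanks to $b_0$.

\subsection{Joining}
Joining two peaks across a gap $g$ will add $b=\log(x_jk(g)D_g)\ge0$ to the sum of their values of $\log(\xi/x_j)$. The random factor $D_g>0$ will satisfy
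\begin{equation}\label{eq:D}
\bbE|D_g-1|^\gga=O^*(\gd),\qquad\bbE D_g^\vt\le1+\Xi(u_0-u_j)+o(\gd),
\end{equation}
with equality in case L. Let $\mathsf p$ be the measure $\nu_j\int_{R_j}^{R_{j+1}}\bbP(b\in\cdot)\dd g$. Nothing below changes if the integral is replaced by a sum over integers, or if its density is perturbed by a negligible relative error. Apply Lemma \ref{lem:compound} to $\mathsf p$ with rate $\theta_j$. Let $\Psi$ be the resulting tail and $\theta_{j+1}$ its exponent.

\begin{lemma}\label{lem:join}
We have $\Psi(x)=(1+O^*(\gd^2))e^{-\theta_{j+1}x}$ for $x\ge0$, and $Y_0=Hy_0+o(\gd^2)$. For $j\ge1$ we have $Y_j=Hy_j(1+O^*(\gd))$ and
\begin{align}
Y_j&\le Hy_j\exp\big(\gs Hu_j/2+\Xi(u_0-u_j)+o(\gd)\big),\label{eq:F1}\\
\Psi(x)&=\exp\big(-\theta_{j+1}x-Y_j(\gs H/2+b_0-\gs)+o(Y_j)\big)\qquad(x\ge\gs H),\label{eq:Psi}
\end{align}
with equality in \eqref{eq:F1} in case L.
\end{lemma}

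\begin{proof}
By definition, $Y_j=\theta_j\nu_j\int_{R_j}^{R_{j+1}}(x_jk(g))^{\theta_{j+1}}\bbE D_g^{\theta_{j+1}}\dd g$. For $\theta'=\vt+O(\gd)$ one has $D^{\theta'}|\log D|\le CH|D-1|^\gga$, so $\bbE D_g^{\theta_{j+1}}=\bbE D_g^\vt+O^*(\gd^2)$. For $j\ge1$, $x_jk(g)$ equals $e^{b_0}(g/R_{j+1})^{-\gs}$ up to a negligible relative error. Moreover
\[
\int_{R_j}^{R_{j+1}}(g/R_{j+1})^{-\gs\theta_{j+1}}\dd g=HR_{j+1}\exp\big(\gs Hu_j/2+O^*(\gd^2)\big).
\]
This gives the claims on $Y_j$. For $j=0$, the corrections in $k$ and the discreteness of $g$ change $H$ by $o(1)$.

Under the tilted law of Lemma \ref{lem:compound}, $\log D_g$ is $O^*(\gd)$ in $L^1$. For $j\ge1$, the law of $\log(R_{j+1}/g)$ is within $O^*(\gd)$ of the uniform law on $[0,H]$. Hence $\tilde Eb=\gs H/2+b_0+o(1)$ and $\tilde E(b-\gs H)_+=o(1)$. The mass of $\mathsf p$ is $o(Y_j)$. The claims on $\Psi$ now follow from \eqref{eq:compound}.
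\end{proof}

The next frequency will be $\nu_{j+1}=\nu_j\Psi(\gs H)$, up to the relative errors in this lemma. Summing \eqref{eq:Psi} over the steps, and using $\log(\theta_j/\theta_0)=-\gs(u_0-u_j)+O(\gd^2)$, we get
\begin{equation}\label{eq:F2}
\log\frac{y_j}{y_0}=-\gs H\sum_{i=1}^ju_i-\Big(\frac{\gs H}2+2b_0\Big)(u_0-u_j)+o(\gd).
\end{equation}

\subsection{Erasing}
After joining we erase the peaks with weight below $x_{j+1}$. The option of visiting one of them is measured by
\[
\mathcal I_j:=\nu_j\int_{R_{j+1}}^\infty\mathrm dg\int_0^{\gs H}\big[(1+x_je^xk(g))^\vt-1\big]\,(-\mathrm d\Psi(x)).
\]
Let $I(z):=\int_0^zv^{-1-\vt}((1+v)^\vt-1)\dd v$. For $\vt<p<1$,
\[
\int_0^\infty v^{-1-p}\big((1+v)^\vt-1\big)\dd v=\frac{\Gamma(-p)\Gamma(p-\vt)}{\Gamma(-\vt)}=\frac1{p-\vt}-\Upsilon+O(p-\vt).
\]
Therefore $I(z)=\log z-\Upsilon+O(z^{-\vt})$ as $z\to\infty$. Integrating by parts, we may replace $\Psi(x)$ by $e^{-\vt x}$ in $\mathcal I_j$, at a relative cost $O^*(\gd)$. The substitution $v=x_je^xk(g)$ then yields
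\begin{equation}\label{eq:Ij}
\mathcal I_j=(1+O^*(\gd))\,\vt y_j\int_0^{\gs H}I(e^{b_0+x})\dd x=\tfrac12Hy_j(\Xi+o(1)).
\end{equation}
By Lemma \ref{lem:join},
\begin{equation}\label{eq:sumI}
2\sum_{i<j}\mathcal I_i=\Xi(u_0-u_j)+o(\gd).
\end{equation}

\subsection{The separatrix}
\begin{lemma}\label{lem:flow}
Suppose that the steps can be performed as long as \eqref{eq:range} holds. In case D the sequence reaches a stage with $y_j<\gd^4$ and $u_j\ge c\gd^{3/2}$. In case L it reaches a stage $j\le C\gd^{-3/2}$ with $u_j\le-\gd^{3/2}$ and $y_j\ge\gd^4$.
\end{lemma}

\begin{proof}
Let $E_0:=y_0e^{\gs Hu_0}$ and $E_{j+1}:=E_je^{-\gs H(u_j+u_{j+1})/2}$. By \eqref{eq:F2}, $E_j\sim y_j$. When we insert \eqref{eq:F2} in \eqref{eq:F1}, the terms containing $b_0$ cancel, and we obtain
\[
Y_j\le HE_j\exp\big(-\gs Hu_j/2-2\Upsilon(u_0-u_j)+o(\gd)\big),
\]
with equality in case L. For $j=0$ there is an additional error $o(\gd^2)$. On the other hand,
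\[
E_j-E_{j+1}=HE_je^{-\gs Hu_j/2}\,\gs\,\frac{u_j+u_{j+1}}2\,(1+O^*(\gd^2)).
\]
Set $J(u):=\int_0^u\gs ve^{2\Upsilon(u_0-v)}\dd v$. Summation gives
\begin{equation}\label{eq:energy}
E_j-J(u_j)\le E_0-J(u_0)+o(\gd^3).
\end{equation}
In case D this holds as long as $u_j\ge0$. In case L it holds with equality, for either sign of $u_j$.

Write $\theta=\vt(1+d)$, so that $d=\gd+O^*(\gd^2)$. We have $E_0=(1+o(\gd))\,\theta\,\Gamma(\theta)^{-2}\gep^\theta r^{-d}$. Using \eqref{eq:theta1} for $u_0$, we find, up to $o(\gd)$,
\begin{align*}
\log E_0&=\log(\vt\gd^2/2)+\gd\big(1-2\vt\psi(\vt)-\vt\gL-\log r\big),\\
\log J(u_0)&=\log(\vt\gd^2/2)+2\log(d/\gd)+\gd\big(\tfrac23\vt\Upsilon-\log(r/g_0)\big).
\end{align*}
By \eqref{eq:dstar}, and since $d=d_*\pm a_*\gd^2$, this gives $E_0-J(u_0)=\mp(\vt a_*+o(1))\gd^3$.

In case D, \eqref{eq:energy} reads $0<E_j\le J(u_j)-c\gd^3$. Thus $u_j\ge c\gd^{3/2}$ and $Y_j\le CHu_j^2<u_j$, so $u_{j+1}>0$ and the argument can be repeated. Consequently $E_j$ decays geometrically. In case L, $E_j\asymp u_j^2+\gd^3$. Hence $Y_j\asymp H(u_j^2+\gd^3)$, and the claim follows.
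\end{proof}

\section{The delocalized side}\label{sec:deloc}

We prove Proposition \ref{prop:main} in case D. A {\sl system} at stage $j$ consists of a family of peaks and of random {\sl bonds} $k(g)D_g$, one for each pair of blocks at distance $g>R_j$. A bond depends only on the blocks strictly between its ends, and bonds are covariant under shifts. Let $\mathcal Z_n$ be the sum, over the sequences of peaks in $n$ given consecutive blocks with gaps larger than $R_j$, of the product of the weights and the bonds. The factors in each term are independent. We construct systems along which $\limsup_nn^{-1}\bbE\log(1+\mathcal Z_n)$ does not decrease, and which satisfy:
\begin{enumerate}
\item[(a)] Weights are $0$ or at least $x_j$, and $\sum'\bbP(\xi_o>x)=\nu_j(x/x_j)^{-\theta_j}$ for $x\ge x_j$.
\item[(b)] If $\xi_o>0$, then $l(o)\le R_{j+1}(1+\log(\xi_o/x_j))$.
\item[(c)] $D_g=1+Q_0+\dots+Q_j$, with $Q_i\ge0$, $\bbE Q_0^\gga=O^*(\gd^2)$ and $\bbE Q_{i+1}^\gga=O^*(y_i)$. Moreover $\bbE(1+Q_{i+1})^\vt-1\le2\mathcal I_i+o(y_i)$ if $g\ge m^3R_{i+1}$.
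\end{enumerate}
Property (c) implies \eqref{eq:D}, by subadditivity and \eqref{eq:sumI}. For $Q_0$ and the last three terms one uses \eqref{eq:elem}.

It is enough to obtain (a) as an upper bound. Indeed, we can then increase the weights by a quantile transformation and supply the missing mass through new peaks of length $0$. This uses auxiliary variables attached to the first block of each peak, and it preserves (b).

\subsection{A general bound on erasing}
Suppose that the gaps exceed $R$ and that $\bbE D_g^\gga\le2$. To {\sl erase} the weights below a threshold means to set them to $0$, and to add to each bond the weight of all the sequences of erased peaks that connect its ends. Let
\[
\varrho:=\sum\nolimits'\bbE[\xi_o^\gga;\text{ erased}]\,(1+l(o)/R)^2\ \sum_{g>R}k(g)^\gga .
\]
Suppose that a distance $g$ is covered by $p$ peaks and $p+1$ gaps. The largest gap is at least $g/[(p+1)\prod_i(1+l(o_i)/R)]$. Since $\gs\gga\le2$, the contribution of these sequences to $D_g$ has $\gga$-moment at most
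\begin{equation}\label{eq:erase}
(p+1)^3(C\varrho)^p .
\end{equation}
The new $\mathcal Z_n$ omits erased peaks at the two ends of a sequence. If $C\varrho<1$, the total weight of the sequences of erased peaks has $\gga$-moment $O(n)$, and the largest bond has $\gga$-moment $O(n^2)$. So the omission costs $O(\log n)$ in $\bbE\log(1+\mathcal Z_n)$.

\subsection{The first system}
Start from Proposition \ref{prop:initD} and erase the weights below $x_0$. By \eqref{eq:momD} with $\theta_1-\gl=\vt-1/H$, we have $\varrho=O^*(\gd^2)$. This gives (c). Multiplying the remaining weights by $e^{l(o)/R_1}$ gives (b). For $l(o)\le\gd^{-3}$ this factor is $1+o(\gd)$. The longer peaks have negligible $\theta_0$-moment even after multiplication, by \eqref{eq:momD}. So \eqref{eq:tailD} gives (a).

\subsection{The induction step}
Declare every sequence of peaks with gaps in $(R_j,R_{j+1}]$ to be a new peak. Its weight is the product of the weights and bonds in the sequence. This leaves $\mathcal Z_n$ unchanged. By independence and (a), the new family satisfies $\sum'\bbP(\xi_o>x_je^x)=\nu_j\Psi(x)$. Each junction adds at most $R_{j+1}$ to the length and at least $b_0$ to $\log(\xi_o/x_j)$, so (b) still holds.

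Now erase the weights below $x_{j+1}=x_je^{\gs H}$, with $R=R_{j+1}$. For the remaining peaks, (a) follows from Lemma \ref{lem:join}, and (b) follows from $1+x\le m(1+x-\gs H)$ for $x\ge\gs H$. The erased peaks have length at most $CHR$, so $\varrho=O^*(y_j)$. By \eqref{eq:erase}, the increment $Q_{j+1}$ of $D_g$ has $\gga$-moment $O^*(y_j)$.

Let $g\ge m^3R$. We split $Q_{j+1}$ into three parts and use the subadditivity of $(1+x)^\vt-1$.

The first part consists of the terms with at least two erased peaks, or with one erased peak and a factor $D-1$ from an adjacent bond. As in \eqref{eq:erase}, its $\gga$-moment is $O^*(\gd y_j)$, and we apply \eqref{eq:elem}. The remaining terms have the form $k(g_1)\xi_ok(g_2)/k(g)$.

The second part consists of those with $\min(g_1,g_2)>\gd^2g$. Its mean is at most $C\nu_jRe^{b_0}m^\gs(\gd^2m^3)^{-\ga}$. This is negligible because $3\ga>\gs+c$.

In the third part, the larger gap is $g(1+O(\gd^2))$. The erased peak is close to one of the two ends, so this part contributes at most $2\mathcal I_j(1+O(\gd^2))$. This proves (c).

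\subsection{Conclusion}
At the stage given by Lemma \ref{lem:flow}, take $\gga':=\vt+u_j/2$. Then
\[
\sum\nolimits'\bbE\xi_o^{\gga'}\ \sum_{g>R_j}\bbE(k(g)D_g)^{\gga'}\le Cy_j/u_j^2\le C\gd<1 .
\]
As in the fractional moment criterion of \cite{DGLT}, subadditivity gives $\bbE\mathcal Z_n^{\gga'}=O(n)$. By Jensen's inequality, $\tf(\gb,h)=0$. \qed

\section{The localized side}\label{sec:loc}

We prove Proposition \ref{prop:main} in case L. An {\sl item} is a set of trajectories together with two block indices $s\le f$, such that every trajectory starts in a block $\le s$ and ends in a block $\ge f$. Its weight is $\xi:=e^\eta\mu_\gb N^{-2}\sum\pi(A)$ and its length is $f-s$. We consider sequences of items in which the trajectories of each item end more than a block before those of the next one begin. The distance from an item to a later one is $g:=s'-f$. We use two operations.
\begin{itemize}
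\item {\sl Joining} concatenates the trajectories of two items. The result has indices $s,f'$ and weight at least $\xi k(g)\xi'$.
\item {\sl Dressing} an item with another one, on either side, adds the concatenations to its own trajectories. The indices are unchanged, and the weight is multiplied by at least $1+k(g)\xi'$.
\end{itemize}

At stage $j$ we have a sequence of items. On an enlarged probability space, we also have four independent IID families: exponential variables $X_i$ of rate $\theta_j$, exponential variables $G_i$ of rate $\nu_j$, and left and right {\sl marks} $(D_i^-,O_i^-)$ and $(D_i^+,O_i^+)$. They satisfy:
\begin{enumerate}
\item[(a)] Item $i$ has weight at least $D_i^-x_je^{X_i}D_i^+$, unless it is {\sl spoiled}, as defined below.
\item[(b)] Its length is at most $R_{j+1}(1+X_i)$. Its distance to item $i+1$ is at most $R_j+G_i+O_i^++O_{i+1}^-$.
\item[(c)] A mark has $D\ge1$ and $0\le O\le5R_{j+1}$. Moreover $\bbE(D-1)^\gga=O^*(\gd)$, $\bbE[D^\gga;O>5R_j/m]=O^*(\gd^2)$ and $\bbE D^\vt=1+\sum_{i<j}\mathcal I_i+o(\gd)$.
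\end{enumerate}
We repeatedly use quantile couplings to turn stochastic domination into almost sure inequalities.

\subsection{The first sequence}
By Proposition \ref{prop:initL}, we can select clusters independently, with frequency $\nu_0$ per block, so that a selected cluster has length at most $\gd^{-3}$ and weight at least $x_0\exp(\min(X_i,\gd^{-7/4}))$. These are the items, and their indices are their first and last rising blocks. An item is spoiled if $X_i>\gd^{-7/4}$. Later, any item that uses a spoiled one is spoiled too. All marks are $(1,0)$.

The distance between two successive clusters is at most $R_0$ plus an exponential variable of negligible rate. The cluster lengths, divided by $\gL$, have a bounded exponential moment. So \eqref{eq:thin} gives (b), after a negligible relative change of $\nu_0$.

\subsection{Joining}
Join items $i$ and $i+1$ whenever $g:=R_j+G_i\le R_{j+1}$. A new item inherits its two outer marks. It satisfies (a) with $X^*:=\sum X_i+\sum b$, where each junction contributes
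\[
b=\log(x_jk(g)D_g),\qquad D_g:=D_i^+D_{i+1}^-\,\frac{k(g+O_i^++O_{i+1}^-)}{k(g)}.
\]
By (c) and \eqref{eq:sumI}, \eqref{eq:D} holds with equality. Also $b\ge b_0-C$, while the distance across the junction is at most $11R_{j+1}$. So the new length is at most $R_{j+1}(1+X^*)$.

The tail of $X^*$ is $(1-|\mathsf p|)\Psi$, where $|\mathsf p|$ is the mass of $\mathsf p$. By lack of memory, the remaining distances are bounded as in (b), with $R_{j+1}$ in place of $R_j$. The families $X^*$, $G$ and the marks are still independent.

\subsection{Erasing and dressing}
Write $R:=R_{j+1}$ and $R':=R_{j+2}$. By Lemma \ref{lem:join} there is a number $p$, equal to $\Psi(\gs H)$ up to the errors stated there, such that
\[
pe^{-\theta_{j+1}x}\le\bbP(X^*>\gs H+x)\le pe^{-\theta_{j+1}(x-1)}\qquad(x\ge0).
\]
Keep the items whose $X^*$ lies in the upper quantile of probability $p$, and erase the others. For a kept item, $X\le X^*-\gs H\le X+1$ with $X$ exponential of rate $\theta_{j+1}$. Its length is then at most $R'(1+X)$. An erased item has length at most $CHR$.

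Consider the space between two successive kept items, and measure it with the variables $G_i$. Its size $G$ is exponential of rate $p\nu_j$. Given $G$, the erased items form a Poisson process of rate $(1-p)\nu_j$ in it. Different spaces are independent. The distance between the two kept items is at most $R+T+O^++O^-$, where
\[
T:=G+B\cdot\#\{\text{erased items}\},\qquad B:=CHR .
\]
By \eqref{eq:thin}, $T$ is dominated by an exponential variable of rate $\nu_{j+1}$, where $\nu_{j+1}$ equals $p\nu_j$ up to a negligible relative error.

The two parts of size $R'$ at the ends of the space are called {\sl zones}. Let $\mathcal G$ be the event that $G>2R'$ and that each zone contains at most $R'/B$ erased items. Its complement has probability at most $2p\nu_jR'+2\nu_jB$, which is negligible. Given $\mathcal G$, the zones are independent, and what lies between them is an independent copy of the whole space.

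Using auxiliary randomness, and no information beyond $\ind_{\mathcal G}$, we declare each zone {\sl open} or not. We do so in such a way that the two decisions are independent, each zone is open with probability $1-\bbP(\mathcal G^c)^{1/2}$, and no zone is open outside $\mathcal G$.

An erased item at depth $g$ in an open zone is a {\sl candidate} if $X^*\le\gs H$ and $x_je^{X^*}k(R+g)\ge1/H$. Dress the adjacent kept item with the first candidate, if there is one. The weight is multiplied by at least $1+z$, where
\[
z:=x_je^{X^*}k(R+g+nB+O+O').
\]
Here $n$ is the number of erased items in between, and $O,O'$ come from the two facing marks. Replace the mark $(D,O)$ of the kept item by $(D(1+z),O+4R')$. If there is no candidate, set $z:=0$ and leave the mark unchanged. The new marks are independent, and (a) holds.

We check the distance bound in (b). Let $\mathcal E$ be the event that a dressing occurs in the space. On $\mathcal E$, given the zones, we have $T'\le T\le T'+4R'$ with $T'$ an independent copy of $T$. The first inequality shows that conditioning on $\mathcal E$ makes $T$ stochastically larger. Hence conditioning on $\mathcal E^c$ makes it smaller. So, given the old and new marks, $T-4R'\ind_{\mathcal E}$ is dominated by an exponential variable of rate $\nu_{j+1}$. This variable can be taken independent of the marks, and (b) follows.

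We check (c). A zone contains a candidate with probability $O^*(y_j)$, and $\bbE z^\gga=O^*(y_j)$, uniformly in the old mark. Multiplying over the steps gives the first two moment bounds, since $O>5R_j/m$ requires a dressing at one of the last two steps before stage $j$. For the third it suffices to show that
\begin{equation}\label{eq:dress}
\bbE\big[D^\vt((1+z)^\vt-1)\big]=\mathcal I_j+o(Hy_j).
\end{equation}
Apply the Palm formula to the candidates. Given a candidate at depth $g$, the following holds with probability $1-O^*(\gd^2)$: its zone is open, it is the first candidate, $nB\le\gd g$, and $O+O'\le10R/m$. Also $\bbE D^\vt=1+O^*(\gd)$. Up to a relative error $O^*(\gd)$, the left side of \eqref{eq:dress} is thus the integral $\mathcal I_j$ restricted to candidates. By the substitution used in \eqref{eq:Ij}, the threshold $1/H$ removes $O(Hy_jI(1/H))$. The restriction to depths below $R'$ removes $O(y_jb_0^2)$. Both are $o(Hy_j)$, which proves \eqref{eq:dress}.

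\subsection{Conclusion}
We finish with a rare stretch strategy, as in \cite{BG}. At the stage given by Lemma \ref{lem:flow}, we have $\log(1/\nu_j)=O^*(\gd^{-3/2})$. Let $x:=\gd^{-13/8}$. By the law of large numbers, the items with $X_i>x$ have lower density at least $\frac12\nu_je^{-\theta_jx}$ per block. The spoiled items have upper density at most $\exp(-\theta_0\gd^{-7/4})$, which is much smaller.

Join the first $n$ unspoiled items with $X_i>x$. For large $n$ their mean spacing is at most $3e^{\theta_jx}/\nu_j$. By concavity of the logarithm, the logarithm of the resulting weight is at least $n$ times
\[
b_0+\gs\log(\nu_jR_{j+1})-\gs u_jx-C\ \ge\ \gd^{-1/8}-O^*(1)\ >0,
\]
up to an additive constant. These items lie in an interval of length $O(n)$, so $\tf(\gb,h)>0$. \qed

\appendix
\section{Frequently used bounds}

\subsection{Estimates on the truncated renewal}
Let $\tau,\tau'$ be independent with law $\hat\bP$, and set
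\[
L_n:=\frac{\hat\mu\,|\tau\cap[0,n)|-n}N,\qquad L'_n:=\frac{\hat\mu^2\,|\tau\cap\tau'\cap[0,n)|-n}N .
\]

\begin{lemma}\label{lem:renewal}
For bounded $a$, the quantities $|\hat\bE L_n|$, $\log\hat\bE e^{aL_n}$ and $\log\hat\bE^{\otimes2}e^{|a|L'_n}$ are at most $O^*(\gb^2+\gep)(1+n/N)$.
\end{lemma}

\begin{proof}
Let $\mathsf u(k):=\hat\bP(k\in\tau)$ and $\mathcal D:=\sum_{k\ge0}(\mathsf u(k)-1/\hat\mu)^2$. We first show that
\begin{equation}\label{eq:twosmall}
\hat\bE\tau_1^2/(N\hat\mu)+\gb^2\mathcal D=O^*(\gb^2+\gep).
\end{equation}
For the first term this is a direct summation. For the second, let $Q(t):=\sum_{n\ge0}\hat\bP(\tau_1>n)e^{int}$. The Fourier transform of $\mathsf u-1/\hat\mu$ is
\[
\frac1{1-\hat\bE e^{it\tau_1}}-\frac1{\hat\mu(1-e^{it})}=\frac{\hat\mu-Q(t)}{\hat\mu(1-e^{it})Q(t)} .
\]
For $t_0\le t\le\pi$ it is bounded in terms of $K(1)$ and $t_0$. For small $t$, put $x:=\lfloor1/t\rfloor$. The terms $n<x$ of $Q(t)$ have real part at least $\frac12\mu(x\wedge N)$. By Abel summation the others have modulus at most $\pi\bP(\tau_1>x)/t$, and they vanish if $x\ge N$. Since $x\bP(\tau_1>x)/\mu(x)\to(1-\ga)_+/\ga$, which is small, we get $|Q(t)|\ge\frac14\mu(N\wedge t^{-1})$ for $t\le t_0(K)$.

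Also $|\hat\mu-Q(t)|\le2\sum_{n\le N}\bP(\tau_1>n)\min(1,nt)$. Parseval's identity and Minkowski's inequality give
\[
\sqrt{\mathcal D}\le C(K)+\frac C{\hat\mu}\sum_{n\le N}\bP(\tau_1>n)\frac{\sqrt n}{\mu(n)} .
\]
Thus $\gb\sqrt{\mathcal D}$ is $O(\gep)$ if $\ga<3/2$, and $O(\gb\log N)$ otherwise. This proves \eqref{eq:twosmall}.

Wald's identity gives $\hat\bE L_n\ge0$. Lorden's inequality \cite{Lorden} states that $\sum_{k=0}^n\mathsf u(k)\le n/\hat\mu+\hat\bE\tau_1^2/\hat\mu^2$. Together they bound $|\hat\bE L_n|$, and they give
\[
\sum_{k=1}^n\mathsf u(k)^2\le n/\hat\mu^2+2\hat\bE\tau_1^2/\hat\mu^3+\mathcal D .
\]
Consider any renewal whose mass function $\mathsf v$ satisfies $\sum_{k=1}^n\mathsf v(k)\le n/M+M'$ for all $n$. Let $F(n)$ be the mean of $(1+v)^{\#\{\text{renewals in }[1,n]\}}$, where $v\ge0$ and $vM'<1$. Then $F(n)=1+v\sum_{k=1}^n\mathsf v(k)F(n-k)$. Induction and Abel summation give
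\[
F(n)\le\frac1{1-vM'}\exp\Big(\frac{vn}{M(1-vM')}\Big).
\]
Apply this with $1+v=e^{|a|M/N}$, to $\tau$ with $M=\hat\mu$ and to $\tau\cap\tau'$ with $M=\hat\mu^2$. This gives the bounds with positive coefficients.

For $a<0$, define $\gl$ by $\log\hat\bE e^{\gl\tau_1}=|a|\hat\mu/N$. Then $\gl\ge(|a|/N)(1-C\hat\bE\tau_1^2/(N\hat\mu))$. Optional stopping at the first renewal in $[n,\infty)$ gives $\hat\bE e^{aL_n}\le e^{(|a|/N-\gl)n}$.
\end{proof}

\subsection{Geometric sums}
Let $X_0,X_1,\dots$ be independent exponential variables of rate $\theta$. Let $\mathsf p$ be a measure on $[0,\infty)$ of mass $|\mathsf p|\in(0,1)$, with $\int e^{\theta b}\mathsf p(\mathrm db)<\infty$. Set
\[
\Psi(x):=\sum_{n\ge0}\int P(X_0+\dots+X_n+b>x)\,\mathsf p^{*n}(\mathrm db).
\]
Let $\theta'\in(0,\theta)$ be the unique solution of $Y:=\theta-\theta'=\theta\int e^{\theta'b}\mathsf p(\mathrm db)$. Let $\tilde E$ be the expectation under the probability proportional to $e^{\theta'b}\mathsf p(\mathrm db)$. The first bound below is Lundberg's inequality.

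\begin{lemma}\label{lem:compound}
For $x\ge0$ we have $(1-|\mathsf p|)\Psi(x)\le e^{-\theta'x}$. If moreover $\theta'\ge c$ and $|\mathsf p|\le1/2$, then
\begin{equation}\label{eq:compound}
e^{\theta'x}\Psi(x)=1-Y\big(\tilde Eb-1/\theta'\big)+O\big(|\mathsf p|+Y\tilde E(b-x)_++Y^2(1+\tilde Eb)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $F(x):=(1-|\mathsf p|)e^{\theta'x}\Psi(x)$, so that $F(x)=e^{\theta'x}$ for $x\le0$. Conditioning on $X_0$ gives $F'(x)=Y(\tilde EF(x-b)-F(x))$ for $x>0$. Hence $F\le1$. Integration gives
\[
F(x)=1+Y\,\tilde E\Big[\int_{-b}^0F-\int_{x-b}^xF\Big],
\]
so $F\ge1-Y\tilde Eb$ on $[0,\infty)$. Insert these two bounds in the last integral. Up to $O(bY\tilde Eb)$, the bracket equals
\[
-\min(b,x)+\frac{e^{-\theta'(b-x)_+}-e^{-\theta'b}}{\theta'}=-b+\frac{1-e^{-\theta'b}}{\theta'}+O((b-x)_+).
\]
Since $Y\tilde Ee^{-\theta'b}=\theta|\mathsf p|$, we obtain \eqref{eq:compound}.
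\end{proof}

In Section \ref{sec:loc} we use the following consequence. Let $G_i$ be exponential of rate $\nu$, let $B_i\ge0$ be IID, and let $P(n\ge i)=(1-p)^i$, all these variables being independent. Suppose that $\nu B_*\le1$ and $Ee^{B_1/B_*}\le C$. The first bound of the lemma applies with $\mathsf p=(1-p)P(B_1\in\cdot)$, and it gives
\begin{equation}\label{eq:thin}
P\Big(G_0+\sum_{i=1}^n(B_i+G_i)>x\Big)\le e^{-\nu'x},\qquad\nu':=\frac{p\nu}{1+C\nu B_*}.
\end{equation}

\end{document}
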